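\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}

\newcommand{\ba}{\bar{a}}
\newcommand{\bb}{\bar{b}}
\newcommand{\bg}{\bar{g}}
\newcommand{\bx}{\bar{x}}
\newcommand{\by}{\bar{y}}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\rest}{\upharpoonright}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Ll}{\mathbb{L}}

\title[Categoricity in universal classes]{A short proof of Shelah's eventual categoricity conjecture in universal classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We give a short proof of Vasey's theorem that, for a universal class, categoricity in one sufficiently large cardinal propagates to all sufficiently large cardinals. Besides compactness and Ramsey's theorem, the only result quoted is Morley's omitting types theorem. The argument treats regular and singular cardinals alike, yields amalgamation, and improves the threshold:

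  \begin{thm}\label{abstract-thm}
    Let $K$ be a universal class, $\kappa := |\tau(K)| + \aleph_0$, and $\chi := \beth_{(2^{\kappa^+})^+}$. Categoricity of $K$ in \emph{one} cardinal $\lambda \ge \chi$ implies categoricity in \emph{every} cardinal $\mu \ge \chi$, as well as amalgamation for the models of size at least $\chi$.
  \end{thm}

  Two further lemmas lower the threshold to $\beth_{(2^\kappa)^+}$ and, for sentences, to the value conjectured by Shelah:

  \begin{thm}\label{abstract-thm-2}
    For a universal $\Ll_{\omega_1, \omega}$ sentence in a countable vocabulary, Theorem \ref{abstract-thm} holds with $\chi = \beth_{\omega_1}$.
  \end{thm}
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The prototype of all categoricity transfers is due to Morley \cite{morley-cip}:

\begin{fact}
  For a countable first-order theory, categoricity in \emph{one} uncountable cardinal implies categoricity in \emph{every} uncountable cardinal.
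\end{fact}

Shelah asked for an infinitary version \cite[Open Problem D.(3a)]{shelahfobook}:

\begin{conjecture}\label{categ-conj}
  For a sentence of $\Ll_{\omega_1, \omega}$, categoricity in \emph{one} cardinal $\lambda \ge \beth_{\omega_1}$ implies categoricity in \emph{every} cardinal $\mu \ge \beth_{\omega_1}$.
\end{conjecture}

His \emph{eventual} categoricity conjecture is the corresponding statement for abstract elementary classes (AECs), with the threshold left unspecified. Vasey confirmed it for universal classes, that is, for classes of structures closed under isomorphisms, substructures, and unions of chains. In what follows, $\kappa := |\tau (K)| + \aleph_0$, and $h(K)$ is the Hanf number of \cite[Definition 2.16]{vasey-2}. All we need to know about it is that $\beth_{\kappa^+} \le h(K) \le \beth_{(2^\kappa)^+}$ (see also \cite[Section 4]{abv}).

\begin{thm}[Theorem 7.3 in \cite{vasey-2}]\label{vasey-thm}
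  Suppose that a universal class $K$ is categorical in a cardinal $\lambda \ge \beth_{h(K)}$. Then for some $\chi < \beth_{h(K)}$, the class $K$ is categorical in every $\mu \ge \chi$ and $K_{\ge \chi}$ has amalgamation.
\end{thm}

The purpose of this paper is to prove Theorem \ref{vasey-thm} directly, in the following stronger form.

\medskip
\noindent\textbf{Main Theorem \ref{main-thm}.}
Let $K$ be a universal class that has arbitrarily large models and is categorical in \emph{some} $\lambda > \kappa$. Set $\chi := \min (\lambda, \beth_{(2^{\kappa^+})^+})$. Then $K$ is categorical in \emph{every} $\mu \ge \chi$, and $K_{\ge \chi}$ has amalgamation.
\medskip

We first recall the earlier proofs. Vasey replaces the substructure relation by an ordering taken from Shelah's structure theory of universal classes \cite[Chapter V]{shelahaecbook2}. He shows that the result is an AEC by building independent trees of models, and then invokes categoricity transfers for tame AECs with primes, which originate in \cite{vasey-1}. Ackerman, Boney, and Vasey \cite{abv} extend this method to multiuniversal classes. A recent preprint \cite{openai} gives a long proof of the eventual categoricity conjecture for all AECs, with no numerical threshold; it also discusses earlier announcements by Esp\'indola.

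The closest work to ours, and the simplest earlier approach that we know of, is that of Hyttinen and Kangas \cite{hk}. They use only quantifier-free types and indiscernibles, and they already reach the bound $\beth_{(2^{\kappa^+})^+}$. They assume, however, that $\lambda$ is \emph{regular} and greater than $\kappa^+$, so Theorem \ref{vasey-thm} is not a case of their result. They obtain amalgamation from a theory of average types. To transfer categoricity upward, they then find a minimal type, put a pregeometry on its realizations, and show that a basis generates the model. (They go on to classify the large models, which we do not attempt.)

The proof given here needs no averages, minimal types, pregeometries, or independence relations. Its starting point is that the model of size $\lambda$ is generated by an indiscernible set. Call a set \emph{small} if it has size at most $\kappa$. There are three steps.

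\begin{enumerate}
  \item No extension of the model of size $\lambda$ realizes a new type over a small subset (Lemma \ref{full-lem}). It is enough to arrange this for \emph{one} set of $\kappa$ generators, because the generators can be permuted. This is why the cofinality of $\lambda$ plays no role.
  \item Consequently, if $A$ is small and $J$ is indiscernible over $Ac$, then $A \cup J$ generates a realization of the type of $c$ over $A$ (Lemma \ref{key-lem}).
  \item Applying the second step twice, once in the source and once in the target, we can extend an embedding by one point (Lemma \ref{one-point-lem}). Amalgamation follows at once, and categoricity follows by back and forth.
\end{enumerate}

Several ingredients are borrowed, although we prove them all. Stretching indiscernibles while omitting a type, and cutting the omitted type down to a small parameter set, are ideas from Morley's original proof. For regular $\lambda > \kappa^+$, versions of the four lemmas of Section \ref{model-sec} appear in \cite[Section 2]{hk}, as does the class $K^\ast$ of Section \ref{embedding-sec}. What we add is the treatment of singular $\lambda$ in the first step, and the third step, which replaces both the averages and the geometry.

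The proof of the main theorem ends in Section \ref{main-sec}. Section \ref{threshold-sec} is a supplement. It answers the question, raised in the introduction of \cite{vasey-2}, of whether the threshold for universal $\Ll_{\omega_1, \omega}$ sentences can be lowered from $\beth_{\beth_{\omega_1}}$ to $\beth_{\omega_1}$. Thus Conjecture \ref{categ-conj} holds for universal sentences. We have not found this in the literature.

The reader needs only a first course in model theory and Fact \ref{morley-fact}. No knowledge of AECs is assumed, and we work in ZFC.

\section{Preliminaries}

Vocabularies are finitary. We identify a structure $M$ with its universe and write $\|M\|$ for its cardinality. For $A \subseteq M$, $\cl^M (A)$ is the substructure generated by $A$. We abbreviate unions by juxtaposition, as in $Ac$ or $AJ$.

\begin{defin}
  A class $K$ of structures in a vocabulary $\tau (K)$ is \emph{universal} if it is closed under isomorphisms, substructures, and unions of $\subseteq$-increasing chains. We write $K_\mu$ and $K_{\ge \mu}$ for its members of size $\mu$ and of size at least $\mu$. The class is \emph{categorical in $\mu$} if $K_\mu$ has exactly one member up to isomorphism. A class has \emph{amalgamation} if whenever $M_0 \subseteq M_1$ and $M_0 \subseteq M_2$ belong to it, $M_1$ and $M_2$ embed into a common member by maps that agree on $M_0$.
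\end{defin}

An $\Ll_{\omega_1, \omega}$ sentence is \emph{universal} if it has the form $\forall \bx \, \phi (\bx)$ with $\phi$ quantifier-free. Its models form a universal class. From now on, $K$ is a universal class and $\kappa := |\tau (K)| + \aleph_0$.

\emph{All types are quantifier-free.} Thus $\tp (\ba / A; M)$ is the set of quantifier-free first-order formulas over $A$ that the finite tuple $\ba$ satisfies in $M$. It does not change when we pass to an extension of $M$, or to a substructure containing $A\ba$, and we often omit $M$. It describes $\cl^M (A \ba)$ up to isomorphism over $A$, and so determines the type of $\ba$ over $\cl^M (A)$.

\begin{remark}\label{local-rmk}
  A structure $M$ belongs to $K$ as soon as its finitely generated substructures do. Indeed, $\cl^M (A) \in K$ follows by induction on $|A|$, since an infinite set is the union of a chain of sets of smaller cardinality. Hence $K$ is the class of all structures that omit a certain set of types over $\emptyset$.
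\end{remark}

\begin{defin}
  A sequence $\seq{\ba_n : n < \omega}$ of \emph{pairwise distinct} finite tuples of the same length is \emph{indiscernible over $A$} if, for $n_0 < \dots < n_k$, the type $\tp (\ba_{n_0} \dots \ba_{n_k} / A)$ depends only on $k$. We omit $A$ when it is empty.
\end{defin}

\begin{lem}[Stretching]\label{stretch-lem}
  Let $\seq{\ba_n : n < \omega}$ be indiscernible over $A$ in $M \in K$, and let $L$ be a linear order with $|L| \ge |A| + \kappa$. There is $N \in K$ of size $|L|$, generated by $A$ and tuples $\seq{\bb_i : i \in L}$, such that
  $$
  \tp (\bb_{i_0} \dots \bb_{i_k} / A; N) = \tp (\ba_0 \dots \ba_k / A; M) \qquad \text{whenever } i_0 < \dots < i_k.
  $$
  We say that $N$ is obtained by \emph{stretching the sequence along $L$ over $A$}.
\end{lem}
\begin{proof}
  Compactness gives a structure $N$ generated by $A$ and such tuples, and it has size $|L|$. Each finitely generated substructure of $N$ embeds into $M$, so $N \in K$ by Remark \ref{local-rmk}.
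\end{proof}

The result that we quote is Morley's omitting types theorem \cite{morley-omitting, chang}; see \cite[VII.5]{shelahfobook} or \cite[Appendix A]{baldwin}, and \cite{keisler} for the second part. By Remark \ref{local-rmk}, the first part applies to universal classes. The second part is needed only in Section \ref{threshold-sec}.

\begin{fact}\label{morley-fact} \
  \begin{enumerate}
    \item Let $\theta$ be an infinite cardinal. Let $K'$ be the class of structures, in a vocabulary of size at most $\theta$, that omit a given set of types. If $K'$ has a member of size at least $\beth_\alpha$ for each $\alpha < (2^\theta)^+$, then some member of $K'$ contains an indiscernible sequence of elements.
    \item If $K'$ is the class of models of an $\Ll_{\omega_1, \omega}$ sentence in a countable vocabulary, the same holds with $\omega_1$ in place of $(2^\theta)^+$.
  \end{enumerate}
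\end{fact}

In either case, if $K'$ is universal then it has arbitrarily large models, by stretching.

\section{The model in the categoricity cardinal}\label{model-sec}

In this section and the next, we assume:

\begin{hypothesis}\label{main-hyp}
  $K$ has arbitrarily large models and is categorical in a cardinal $\lambda > \kappa$.
\end{hypothesis}

By Fact \ref{morley-fact}, we can fix an indiscernible sequence of elements in some member of $K$. For a cardinal $\mu \ge \kappa$, let $F (\mu) \in K_\mu$ be the result of stretching it along $\mu$ over $\emptyset$, and call the generators $\seq{e_i : i < \mu}$. For $X \subseteq \mu$, let $F (X)$ be the substructure generated by $\{e_i : i \in X\}$. By categoricity, \emph{every member of $K_\lambda$ is isomorphic to $F (\lambda)$}.

\begin{lem}\label{indisc-lem}
  Suppose that $M$ embeds into some $F (\mu)$, and let $A \subseteq M$ and $n < \omega$. Every set $Y \subseteq M^n$ with $|Y| > |A| + \kappa$ contains a sequence indiscernible over $A$. In particular, $M$ realizes at most $|A| + \kappa$ types of $n$-tuples over $A$.
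\end{lem}
\begin{proof}
  We may take $M = F (\mu)$. Set $\nu := |A| + \kappa$, and choose $X \subseteq \mu$ with $|X| \le \nu$ and $A \subseteq F (X)$. Each member of $Y$ has the form $\bar{t} (\bar{e}_s)$, where $\bar{t}$ is a tuple of terms, $s$ is a finite sequence from $\mu$, and $\bar{e}_s$ is the corresponding sequence of generators.

  The position of an ordinal relative to $X$ is determined by the least element of $X$ that is greater than or equal to it (if there is one), and by whether equality holds. So in $(\mu, <)$ there are at most $\nu$ types of finite sequences over $X$. Hence $Y$ contains distinct tuples $\bar{t} (\bar{e}_{s_k})$, $k < \omega$, with the same $\bar{t}$ and with all the $s_k$ of the same type over $X$ in $(\mu, <)$.

  By Ramsey's theorem, we may also assume that the type of $s_k s_l$ over $\emptyset$ in $(\mu, <)$ is the same for all $k < l$. Types in a linear order are determined by comparisons of pairs, so $\seq{s_k : k < \omega}$ is indiscernible over $X$ in $(\mu, <)$. It follows that $\seq{\bar{t} (\bar{e}_{s_k}) : k < \omega}$ is indiscernible over $F (X)$, and so over $A$.

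  For the last assertion, let $Y$ consist of one realization of each type.
\end{proof}

The bound on the number of types has its usual consequence.

\begin{lem}[Symmetry]\label{sym-lem}
  If $\seq{\ba_n : n < \omega}$ is indiscernible in a member of $K$, then for each $n$ the type of $\ba_0 \dots \ba_n$ over $\emptyset$ is unchanged when the $\ba_i$ are permuted.
\end{lem}
\begin{proof}
  We need a linear order $L = L_0 \cup L_1$ with $|L_0| \le \kappa$ and $|L_1| = \kappa^+$, in which a point of $L_0$ lies strictly between any two points of $L_1$. To get one, let $\rho$ be the least cardinal with $2^\rho > \kappa$ and order ${}^\rho 2$ lexicographically. Let $L_0$ consist of the eventually zero sequences, and let $L_1$ consist of $\kappa^+$ of the others.

  If the lemma fails, then some formula $\phi$ holds of $\ba_0 \dots \ba_n$ but fails once two adjacent tuples $\ba_k, \ba_{k + 1}$ are swapped. Stretch the sequence along $\lambda + L + \omega$, obtaining $N \in K_\lambda$ with generating tuples $\bb_i$. Fill the places of $\phi$ before $k$ with tuples indexed increasingly in $\lambda$, and the places after $k + 1$ with tuples indexed increasingly in $\omega$. This gives a formula $\psi (\bx, \by)$ over a finite set $C$ such that, for distinct $i, j \in L$, $\psi (\bb_i, \bb_j)$ holds exactly when $i < j$. The $\kappa^+$ tuples $\bb_i$, $i \in L_1$, then have distinct types over $C \cup \bigcup_{j \in L_0} \bb_j$. Since $N \cong F (\lambda)$, this contradicts Lemma \ref{indisc-lem}.
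\end{proof}

Thus for $X \subseteq \mu$, every injection $X \to \mu'$ induces an embedding $F (X) \to F (\mu')$, and every permutation of $\mu$ induces an automorphism of $F (\mu)$. We use these automorphisms in the next lemma, which is the point at which \cite{hk} first needs $\lambda$ to be regular for a saturation argument.

\begin{lem}\label{full-lem}
  Let $M \in K_\lambda$ and $M \subseteq N \in K$. If $A \subseteq M$ and $|A| \le \kappa$, then every $1$-type over $A$ that is realized in $N$ is realized in $M$.
\end{lem}
\begin{proof}
  Say that $M \in K$ is \emph{full over} $A \subseteq M$ if no extension of $M$ in $K$ realizes a $1$-type over $A$ that $M$ omits. This property is invariant under isomorphisms. It persists when $M$ is replaced by an extension in $K$, and when $A$ is replaced by any subset of $\cl^M (A)$. By categoricity, it suffices to find one member of $K_\lambda$ that is full over all its subsets of size at most $\kappa$.

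  \underline{Claim}: If $M \in K_\lambda$, $A \subseteq M$, and $|A| < \lambda$, then some extension of $M$ in $K_\lambda$ is full over $A$.

  \underline{Proof of Claim}: If not, then every extension of $M$ in $K_\lambda$ has a further extension realizing a new type over $A$. The latter can be taken in $K_\lambda$, as it only needs one more generator. Repeat this $(|A| + \kappa)^+ \le \lambda$ times, taking unions at limits. The final union is in $K_\lambda$ and realizes more than $|A| + \kappa$ types over $A$, contrary to Lemma \ref{indisc-lem}. $\dagger_{\text{Claim}}$

  Using the claim, build a continuous increasing chain $\seq{M_i : i < \lambda}$ in $K_\lambda$, with enumerations $M_i = \{m_{i, j} : j < \lambda\}$, such that $M_{i + 1}$ is full over
  $$
  A_i := \{m_{j, k} : j, k \le i\}.
  $$
  Note that $|A_i| < \lambda$. The union $M^\ast$ of the chain is in $K_\lambda$, is full over every $A_i$, and equals $\bigcup_{i < \lambda} A_i$. By categoricity, we may identify $M^\ast$ with $F (\lambda)$.

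  The union of a chain of sets of size less than $\kappa$ has size at most $\kappa$. Since there are $\lambda > \kappa$ generators, some $A_i$ therefore contains $\kappa$ of them. So $M^\ast$ is full over $F (X)$ for \emph{some} $X \subseteq \lambda$ of size $\kappa$. Any other subset of $\lambda$ of size $\kappa$ is the image of $X$ under a permutation of $\lambda$. By Lemma \ref{sym-lem}, $M^\ast$ is thus full over $F (X)$ for \emph{every} $X \subseteq \lambda$ of size $\kappa$. Each subset of $M^\ast$ of size at most $\kappa$ is contained in such an $F (X)$.
\end{proof}

By stretching, we turn this into a statement about arbitrary members of $K$.

\begin{lem}\label{key-lem}
  Let $M \in K$, $c \in M$, and $A \subseteq M$ with $|A| \le \kappa$. If a sequence $J = \seq{a_n : n < \omega}$ of elements of $M$ is indiscernible over $Ac$, then $\tp (c / A)$ is realized in $\cl^M (AJ)$.
\end{lem}
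\begin{proof}
  Stretch $J$ along $\lambda$ over $Ac$, obtaining $N \in K$ and $J' = \seq{b_i : i < \lambda}$. The substructure $\cl^N (AJ')$ has size $\lambda$, so by Lemma \ref{full-lem} it contains a realization of $\tp (c / A)$. Write this realization as $t (b_{i_0}, \dots, b_{i_k})$, where $t$ is a term with parameters in $A$ and $i_0 < \dots < i_k$. Then $t (a_0, \dots, a_k) \in \cl^M (AJ)$ has the same type over $A$.
\end{proof}

\section{Extending embeddings}\label{embedding-sec}

We continue to assume Hypothesis \ref{main-hyp}. The small members of $K$ need not be related to the large ones \cite[Section 1]{hk}, so we pass to a subclass.

\begin{defin}
  Let $K^\ast$ be the class of $M \in K$ such that $\|M\| > \kappa$ and every substructure of $M$ of size $\kappa^+$ embeds into $F (\kappa^+)$.
\end{defin}

\begin{remark}\label{star-rmk}
  If $M_0 \in K_{\kappa^+}$ embeds into some $F (\mu)$, then its image lies in $F (X)$ for some $X$ of size $\kappa^+$. So $M_0$ embeds into $F (\kappa^+)$ by Lemma \ref{sym-lem}. This has two consequences.
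  \begin{enumerate}
    \item\label{star-1} $K^\ast$ contains $F (\mu)$ for every $\mu > \kappa$. It also includes $K_{\ge \lambda}$, since in a model of size at least $\lambda$ any $\kappa^+$ elements lie in a substructure of size $\lambda$.
    \item\label{star-2} Suppose that $M_0 \in K_{\kappa^+}$ and some extension of $M_0$ in $K$ contains a sequence indiscernible over $M_0$. Then $M_0$ embeds into $F (\kappa^+)$, since stretching the sequence along $\lambda$ over $M_0$ puts $M_0$ inside a member of $K_\lambda$.
  \end{enumerate}
\end{remark}

The next lemma is the heart of the proof.

\begin{lem}[One-point extension]\label{one-point-lem}
  Let $M \in K^\ast$ and $c \in M$, and suppose that $N$ embeds into some $F (\mu)$. If $M_0$ is a substructure of $M$ with $\kappa < \|M_0\| < \|N\|$, then every embedding of $M_0$ into $N$ extends to $\cl^M (M_0 c)$.
\end{lem}
\begin{proof}
  After renaming, the embedding is an inclusion, so $M_0$ is a substructure of both $M$ and $N$. We must realize $p := \tp (c / M_0; M)$ in $N$. By Lemma \ref{indisc-lem}, $N$ contains a sequence $J$ of elements that is indiscernible over $M_0$.

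  \underline{Claim}: If $A \subseteq M_0$ and $|A| \le \kappa$, then $p \rest A$ is realized in $\cl^N (AJ)$.

  \underline{Proof of Claim}: Pick $Y \subseteq M_0$ of size $\kappa^+$. As $M \in K^\ast$, the structure $\cl^M (AYc)$ embeds into $F (\kappa^+)$. So by Lemma \ref{indisc-lem}, $Y$ contains a sequence $I$ indiscernible over $Ac$. Lemma \ref{key-lem}, applied in $M$, gives a realization $d$ of $p \rest A$ in $\cl^M (AI) \subseteq M_0$. Since $d \in M_0$, it realizes $p \rest A$ in $N$ too, and $J$ is indiscernible over $Ad$. Now Lemma \ref{key-lem}, applied in $N$, gives a realization of $\tp (d / A; N) = p \rest A$ in $\cl^N (AJ)$. $\dagger_{\text{Claim}}$

  Suppose that $N$ omits $p$. For each $b \in N$, choose a formula $\phi_b \in p$ that is false of $b$. Let $A_0 := \emptyset$, and let $A_{n + 1}$ consist of $A_n$ and the parameters of the formulas $\phi_b$ for $b \in \cl^N (A_n J)$. Since $J$ is countable, $A := \bigcup_{n < \omega} A_n$ is a subset of $M_0$ of size at most $\kappa$. Every $b \in \cl^N (AJ)$ lies in some $\cl^N (A_n J)$, so $\phi_b \in p \rest A$. Thus $\cl^N (AJ)$ omits $p \rest A$, contradicting the claim.
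\end{proof}

We first apply Lemma \ref{one-point-lem} with $N = F (\mu)$. This shows that the members of $K^\ast$ can themselves serve as $N$.

\begin{lem}\label{embed-lem}
  Let $M \in K^\ast$ and $\mu > \|M\|$. If $M_0$ is a substructure of $M$ with $\|M_0\| > \kappa$, then every embedding of $M_0$ into $F (\mu)$ extends to $M$. In particular, $M$ embeds into $F (\mu)$.
\end{lem}
\begin{proof}
  Well-order $M$ and add its elements to the domain one at a time by Lemma \ref{one-point-lem}, taking unions at limits. For the last assertion, start from any $M_0$ of size $\kappa^+$, which embeds into $F (\kappa^+)$ and hence into $F (\mu)$.
\end{proof}

\begin{thm}\label{star-thm} \
  \begin{enumerate}
    \item If $M_0 \subseteq M_1$ and $M_0 \subseteq M_2$ are in $K^\ast$ and $\mu > \|M_1\| + \|M_2\|$, then $M_1$ and $M_2$ embed into $F (\mu)$ by maps that agree on $M_0$.
    \item Every $M \in K^\ast$ of size $\mu > \kappa^+$ is isomorphic to $F (\mu)$.
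  \end{enumerate}
\end{thm}
\begin{proof} \
  \begin{enumerate}
    \item By Lemma \ref{embed-lem}, we can embed $M_1$ into $F (\mu)$, and then extend to $M_2$ the restriction of this embedding to $M_0$.
    \item Both $M$ and $F (\mu)$ belong to $K^\ast$, and by Lemma \ref{embed-lem} both embed into $F (\mu^+)$. So Lemma \ref{one-point-lem} applies in both directions. That is, an isomorphism between substructures of $M$ and $F (\mu)$, of size strictly between $\kappa$ and $\mu$, can be extended so that its domain, or its range, contains any prescribed element.

      Start with an embedding into $F (\mu)$ of a substructure of $M$ of size $\kappa^+$. Enumerate both models in order type $\mu$ and go back and forth, adding one generator at each successor stage and taking unions at limits. At stage $i < \mu$ the domain has size at most $\kappa^+ + |i| < \mu$, so the construction can continue. Its union is the desired isomorphism. \qedhere
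  \end{enumerate}
\end{proof}

\section{Categoricity in universal classes}\label{main-sec}

It remains to see that $K^\ast$ contains all the large members of $K$.

\begin{lem}\label{large-lem}
  Assume Hypothesis \ref{main-hyp}. Every $M \in K$ of size at least $\beth_{(2^{\kappa^+})^+}$ belongs to $K^\ast$.
\end{lem}
\begin{proof}
  Let $M_0$ be a substructure of $M$ of size $\kappa^+$. Add constants for its elements, and let $K'$ consist of the expansions of members of $K$ that satisfy the quantifier-free diagram of $M_0$. This is a universal class in a vocabulary of size $\kappa^+$, and it contains an expansion of $M$. By Fact \ref{morley-fact}, some member of $K'$ contains an indiscernible sequence. In other words, some extension of $M_0$ in $K$ contains a sequence indiscernible over $M_0$. Now apply Remark \ref{star-rmk}.(\ref{star-2}).
\end{proof}

\begin{thm}\label{main-thm}
  Let $K$ be a universal class that has arbitrarily large models and is categorical in \emph{some} $\lambda > \kappa = |\tau (K)| + \aleph_0$. Set $\chi := \min (\lambda, \beth_{(2^{\kappa^+})^+})$. Then $K$ is categorical in \emph{every} $\mu \ge \chi$, and $K_{\ge \chi}$ has amalgamation.
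\end{thm}
\begin{proof}
  By Remark \ref{star-rmk}.(\ref{star-1}) and Lemma \ref{large-lem}, $K_{\ge \chi} \subseteq K^\ast$. Amalgamation is then the first part of Theorem \ref{star-thm}. If $\mu \ge \chi$ and $\mu \neq \lambda$, then $\mu > \kappa^+$, so by the second part $F (\mu)$ is the only member of $K_\mu$ up to isomorphism.
\end{proof}

\begin{proof}[Proof of Theorems \ref{abstract-thm} and \ref{vasey-thm}]
  Let $\chi := \beth_{(2^{\kappa^+})^+}$. If $K$ is categorical in some $\lambda \ge \chi$, then it has arbitrarily large models by Fact \ref{morley-fact} and stretching. So Theorem \ref{main-thm} gives Theorem \ref{abstract-thm}. Moreover,
  $$
  (2^{\kappa^+})^+ \le \beth_{\kappa + 3} < \beth_{\kappa^+} \le h (K).
  $$
  Hence $\chi < \beth_{h (K)}$, and Theorem \ref{vasey-thm} follows from Theorem \ref{abstract-thm}.
\end{proof}

\section{Lowering the threshold}\label{threshold-sec}

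The threshold in Theorem \ref{main-thm} comes from Lemma \ref{large-lem} alone. We now improve that lemma by two standard arguments. One bounds the length of the order property, as in Grossberg and Shelah \cite{grsh}. The other is Shelah's construction of indiscernibles from a nonsplitting type \cite[I.2]{shelahfobook}.

\begin{hypothesis}
  Hypothesis \ref{main-hyp} holds. If $K$ is the class of models of a universal $\Ll_{\omega_1, \omega}$ sentence in a countable vocabulary, set $\delta := \omega_1$. Otherwise, set $\delta := (2^\kappa)^+$.
\end{hypothesis}

Note that $\beth_\delta$ is a strong limit cardinal of cofinality greater than $\kappa$. Say that a quantifier-free formula $\phi (\bx, \by)$ without parameters \emph{orders} a linearly indexed sequence $\seq{\ba_i : i \in L}$ if, for distinct $i, j \in L$, $\phi (\ba_i, \ba_j)$ holds exactly when $i < j$.

\begin{lem}\label{order-lem}
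  There is a cardinal $\theta$ with $\kappa^+ \le \theta < \beth_\delta$ such that no formula orders a sequence of length $\theta^+$ in a member of $K$.
\end{lem}
\begin{proof}
  Given $\phi$, let $K^\phi$ be the class of structures $(M, <, \bg)$ in which $M \in K$, $<$ linearly orders $M$, $\bg$ is a finite tuple of unary functions, and $\phi$ orders $\seq{\bg (a) : a \in M}$. This is a universal class, and it is axiomatized by an $\Ll_{\omega_1, \omega}$ sentence if $K$ is. If $\phi$ orders a sequence of length a cardinal $\nu \ge \kappa$ in a member of $K$, then the substructure generated by that sequence expands to a member of $K^\phi$ of size $\nu$.

  No member of $K^\phi$ contains an indiscernible sequence $\seq{a_n : n < \omega}$. Otherwise $\seq{\bg (a_n) : n < \omega}$ would be indiscernible in a member of $K$, with exactly one of $\phi (\bg (a_0), \bg (a_1))$ and $\phi (\bg (a_1), \bg (a_0))$ true, contrary to Lemma \ref{sym-lem}. By Fact \ref{morley-fact}, the sizes of the members of $K^\phi$ are therefore bounded below $\beth_\delta$. There are only $\kappa$ formulas, so one bound $\theta$ serves for all of them.
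\end{proof}

\begin{lem}\label{split-lem}
  Let $\theta$ be as in Lemma \ref{order-lem}, and let $M \in K$ have size greater than $2^\theta$. For every $B \subseteq M$ with $|B| \le \theta$, $M$ contains a sequence indiscernible over $B$.
\end{lem}
\begin{proof}
  There are at most $2^\theta$ types over a set of size $\theta$, and $(2^\theta)^\theta = 2^\theta$. So in $\theta^+$ steps we can build a set $D$, with $B \subseteq D \subseteq M$ and $|D| \le 2^\theta$, that has the following property: every $1$-type over a subset of $D$ of size at most $\theta$ that is realized in $M$ is realized in $D$. Fix $c \in M \setminus D$.

  \underline{Claim}: There is a set $A$, with $B \subseteq A \subseteq D$ and $|A| \le \theta$, such that any two finite tuples from $D$ with the same type over $A$ have the same type over $Ac$.

  \underline{Proof of Claim}: Suppose not. By induction on $i < \theta^+$, choose $\ba_i, \bb_i, c_i$ from $D$ and a formula $\phi_i$ without parameters such that, setting $A_i := B \cup \bigcup_{j < i} \ba_j \bb_j c_j$:
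  \begin{enumerate}
    \item $\ba_i$ and $\bb_i$ have the same type over $A_i$.
    \item $\phi_i (c, \ba_i) \wedge \neg \phi_i (c, \bb_i)$ holds.
    \item $c_i$ realizes $\tp (c / A_i \ba_i \bb_i)$.
  \end{enumerate}
  The first two conditions can be met because the claim fails for $A_i$; any parameters from $A_i$ are appended to both tuples. The third can be met by the choice of $D$.

  For $\theta^+$ many indices, $\phi_i$ is one fixed formula $\phi$. For two such indices $i \neq j$, the equivalence $\phi (c_i, \ba_j) \leftrightarrow \phi (c_i, \bb_j)$ holds when $i < j$, by the first condition. It fails when $j < i$, by the other two. So one formula orders the corresponding tuples $c_i \ba_i \bb_i$, contradicting Lemma \ref{order-lem}. $\dagger_{\text{Claim}}$

  Now choose $d_n \in D$ realizing $\tp (c / A d_0 \dots d_{n - 1})$ for $n < \omega$. These elements are distinct, as $c \notin D$. For $n_0 < \dots < n_k$ we have
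  $$
  \tp (d_{n_0} \dots d_{n_{k - 1}} d_{n_k} / A) = \tp (d_{n_0} \dots d_{n_{k - 1}} c / A),
  $$
  and by the claim the right side is determined by $\tp (d_{n_0} \dots d_{n_{k - 1}} / A)$. Induction on $k$ shows that $\seq{d_n : n < \omega}$ is indiscernible over $A$.
\end{proof}

\begin{thm}\label{sharp-thm}
  There is $\chi < \beth_\delta$ such that $K$ is categorical in every $\mu \ge \chi$ and $K_{\ge \chi}$ has amalgamation.
\end{thm}
\begin{proof}
  Let $\chi := (2^\theta)^+$, with $\theta$ as in Lemma \ref{order-lem}. Then $\kappa^+ < \chi < \beth_\delta$. By Lemma \ref{split-lem} and Remark \ref{star-rmk}.(\ref{star-2}), $K_{\ge \chi} \subseteq K^\ast$. Apply Theorem \ref{star-thm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract-thm-2}]
  If the sentence is categorical in some $\lambda \ge \beth_{\omega_1}$, then it has arbitrarily large models, by the second part of Fact \ref{morley-fact} and stretching. So Theorem \ref{sharp-thm} applies with $\delta = \omega_1$.
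\end{proof}

\begin{remark}
  In the same way, Theorem \ref{abstract-thm} holds for every universal class with $\chi = \beth_{(2^\kappa)^+}$. The examples in \cite[Section 1]{hk} and \cite[Example 4.1]{mav} show that the cardinal $\beth_{\omega_1}$ in Theorem \ref{abstract-thm-2} cannot be lowered.
\end{remark}

\begin{thebibliography}{Mor65b}

\bibitem[ABV19]{abv}
Nathanael Ackerman, Will Boney, and Sebastien Vasey, \emph{Categoricity in multiuniversal classes}, Annals of Pure and Applied Logic \textbf{170} (2019). arXiv:1804.09067.

\bibitem[Bal09]{baldwin}
John~T. Baldwin, \emph{Categoricity}, University Lecture Series, vol.~50, American Mathematical Society, 2009.

\bibitem[Cha68]{chang}
C.~C. Chang, \emph{Some remarks on the model theory of infinitary languages}, The syntax and semantics of infinitary languages, Lecture Notes in Mathematics, vol.~72, Springer, 1968, pp.~36--63.

\bibitem[GS86]{grsh}
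Rami Grossberg and Saharon Shelah, \emph{On the number of nonisomorphic models of an infinitary theory which has the infinitary order property. Part A}, The Journal of Symbolic Logic \textbf{51} (1986), 302--322.

\bibitem[HK18]{hk}
Tapani Hyttinen and Kaisa Kangas, \emph{Categoricity and universal classes}, Mathematical Logic Quarterly \textbf{64} (2018). arXiv:1712.08532.

\bibitem[Kei71]{keisler}
H.~Jerome Keisler, \emph{Model theory for infinitary logic}, North-Holland, 1971.

\bibitem[MV18]{mav}
Marcos Mazari-Armida and Sebastien Vasey, \emph{Universal classes near $\aleph_1$}, The Journal of Symbolic Logic \textbf{83} (2018). arXiv:1712.02880.

\bibitem[Mor65a]{morley-cip}
Michael Morley, \emph{Categoricity in power}, Transactions of the American Mathematical Society \textbf{114} (1965), 514--538.

\bibitem[Mor65b]{morley-omitting}
Michael Morley, \emph{Omitting classes of elements}, The theory of models, North-Holland, 1965, pp.~265--273.

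\bibitem[Ope26]{openai}
OpenAI, \emph{Eventual categoricity for abstract elementary classes}, preprint, September 24, 2026. \url{https://github.com/openai/math}.

\bibitem[She90]{shelahfobook}
Saharon Shelah, \emph{Classification theory and the number of non-isomorphic models}, 2nd ed., North-Holland, 1990.

\bibitem[She09]{shelahaecbook2}
Saharon Shelah, \emph{Classification theory for abstract elementary classes 2}, Studies in Logic, vol.~20, College Publications, 2009.

\bibitem[Vas17a]{vasey-1}
Sebastien Vasey, \emph{Shelah's eventual categoricity conjecture in universal classes: Part I}, Annals of Pure and Applied Logic \textbf{168} (2017), 1609--1642.

\bibitem[Vas17b]{vasey-2}
Sebastien Vasey, \emph{Shelah's eventual categoricity conjecture in universal classes: Part II}, Selecta Mathematica \textbf{23} (2017). arXiv:1602.02633.

\end{thebibliography}

\end{document}
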